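\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\varkappa}
\newcommand{\kap}{\varkappa^+}
\newcommand{\kl}{\varkappa_{\ell}}
\newcommand{\kn}{\varkappa_{n\ell}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\1}{\mathbf{1}}

\title{Nonlocal Fisher--KPP equations: Fronts which do not converge to a traveling wave}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a Fisher--KPP front with nonlocal competition need not converge to a traveling wave, even if the competition kernel is even and positive definite and the solution tends to the constant equilibrium behind the front. Instead, the front advances in bursts which recur forever. For the doubly nonlocal equation with a critical dispersal kernel, this happens for step-like initial data, and we find the exact strength of long-range competition at which macroscopic bursts appear. For the classical nonlocal equation, we construct a smooth kernel and compactly supported data for which Bramson's shift has no limit.
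\end{abstract}

\section{Introduction}

We consider, on the real line, the doubly nonlocal equation
\begin{equation}\label{eq:J}
u_t=\kap a^+*u-mu-u\,(\kl u+\kn\, a^-*u)
\end{equation}
and its diffusive counterpart
\begin{equation}\label{eq:D}
u_t=u_{xx}+u\,(1-\phi*u).
\end{equation}
Here $a^\pm$ and $\phi$ are probability densities. The positive equilibrium is $\theta=\beta/(\kl+\kn)$ for \eqref{eq:J}, where $\beta:=\kap-m$, and $\theta=1$ for \eqref{eq:D}.

A traveling wave is a solution $\psi(x-ct)$ with a bounded continuous profile such that $\psi(-\infty)=\theta$ and $\psi(+\infty)=0$; monotonicity is not required. A solution $u$ \emph{converges to a traveling wave} if $u(t,\cdot+\xi(t))\to\psi$ locally uniformly as $t\to\infty$, for some profile $\psi$ and some $\xi(t)\to\infty$. For the local Fisher--KPP equation with Heaviside initial data, this is the theorem of Kolmogorov, Petrovskii and Piskunov \cite{KPP}.

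Finkelshtein, Kondratiev and Tkachov \cite{FKT1,FKT2} established the existence, speeds and uniqueness of waves for \eqref{eq:J} under the condition $\kap a^+\ge\theta\kn a^-$, which yields a comparison principle. Without comparison, the known obstacle to convergence is the Turing instability of $\theta$. It is absent when the competition kernel has a positive Fourier transform. We show that convergence can nevertheless fail in that case.

For \eqref{eq:J} we assume that local competition dominates,
\begin{equation}\label{A1}\tag{A1}
\kap>m>0,\qquad \kl>\kn>0,
\end{equation}
that $a^+$ is even and, for some $\sigma>0$, $\nu>2$, $C>1$,
\begin{equation}\label{A2}\tag{A2}
C^{-1}\le a^+(x)\,e^{\sigma|x|}(1+|x|)^{\nu}\le C,\qquad x\in\R,
\end{equation}
and that
\begin{equation}\label{A3}\tag{A3}
\kap\int_\R(1-\sigma x)\,e^{\sigma x}a^+(x)\,dx\ge\frac{\kap+m}{2}.
\end{equation}
Such kernels belong to the critical case of \cite{FKT2}. The example $a^+(x)=\alpha e^{-\sigma|x|}/(1+|x|^\nu)$ from that paper satisfies \eqref{A3} for all small $\sigma$. The linear spreading speed $c_*$ and the characteristic function $\h$ are given by
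\[
\h(\mu):=\kap\int_\R a^+(x)e^{\mu x}dx-m-c_*\mu,\qquad \h(\sigma)=0.
\]
The strength of the nonlocal competition will be measured by
\[
p:=\frac\beta2\Bigl(1-\sqrt{\frac{\kl-\kn}{\kl+\kn}}\Bigr)\in\Bigl(0,\frac\beta2\Bigr).
\]

We locate the front by $X_u(t):=\sup\{x\mid u(t,x)\ge\eta\theta\}$, where the level $\eta\in(0,\frac12)$ is fixed in Section~\ref{sec:est}. Given a length $L$, a speed $c$ and a curve $M(t)$, consider two properties of a solution.
\begin{enumerate}
\item[(F)] $|X_u(t)-M(t)|\le3L$ for all $t\ge0$. Moreover, $u(t,x)\to\theta$ when $t\to\infty$ and $X_u(t)-x\to\infty$ with $x\ge0$.
\item[(O)] There are $\delta,\tau,K>0$, independent of $L$, such that every interval of length $KL$ in $[0,\infty)$ contains a time $t$ with
\[
X_u(t+\tau L)-X_u(t)\ge(c\tau+\delta)L.
\]
\end{enumerate}

Our first result concerns the doubly nonlocal equation.

\begin{theorem}\label{thm:J}
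Let \eqref{A1}--\eqref{A3} hold, $c=c_*$ and $M(t)=c_*t-\frac\nu\sigma\log(1+t)$. Let $a^-$ have mass $\frac12$ in each of the intervals $\{|x\pm L|\le1/L\}$. Let $0\le u_0\le\theta$, with $u_0=0$ on $(0,\infty)$ and $u_0\ge\theta/2$ on $[-L^2,0]$. If $L$ is large enough, uniformly in $a^-$ and $u_0$, then the solution to \eqref{eq:J} has the following properties.
\begin{enumerate}[label=\arabic*)]
\item Property \textup{(F)} holds.
\item If $p>\h(\sigma/2)$, then \textup{(O)} holds and $u$ does not converge to a traveling wave.
\item If $p<\h(\sigma/2)$, then \textup{(O)} fails: for a constant $Y_*$,
\[
\limsup_{t\to\infty}|X_u(t)-M(t)-Y_*L|=o(L)\quad\text{as }L\to\infty.
\]
\end{enumerate}
\end{theorem}

Strict convexity gives $\h(\sigma/2)<\beta/2$. Hence case 2) occurs for every admissible $a^+$, as soon as $\kn$ is close enough to $\kl$.

Our second result concerns \eqref{eq:D}. Put $r=0.21$ and
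\begin{equation}\label{eq:rho}
\rho:=0.6279\,\delta_0+0.328\,\delta_1+r^2\1_{[R,R+1]}(x)\,dx .
\end{equation}
Write $\check\rho$ for the reflection of $\rho$. Fix an even probability density $\omega\in C_c^\infty(-1,1)$ with $\widehat\omega>0$, for instance a normalized product of a Gaussian and the autocorrelation of a bump function. Let $\phi$ be the image of $\rho*\check\rho$ under $x\mapsto Lx$, convolved with $L\omega(L\,\cdot)$. Then $\phi$ is smooth, even and compactly supported. Since $|\widehat\rho|>\frac14$, we have $\widehat\phi>0$ everywhere.

\begin{theorem}\label{thm:D}
Let $c=2$, $M(t)=2t-\frac32\log(1+t)$ and
\[
\Psi(x):=\min\{1,\ e^{-(1-r)x},\ e^{rRL-x}\}.
\]
Let $u_0$ be $1$-Lipschitz, with $0\le u_0\le\Psi$, $u_0=0$ on $[4RL,\infty)$ and $u_0\ge\Psi/2$ on $[-L^2,3RL]$. If $R$ is large and $L\ge L_0(R)$, then the solution to \eqref{eq:D} satisfies \textup{(F)} and \textup{(O)}, and it does not converge to a traveling wave. In particular, $X_u(t)-2t+\frac32\log t$ is bounded as $t\to\infty$ but has no limit.
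\end{theorem}

Both theorems cover smooth compactly supported data, and Theorem~\ref{thm:J} covers the Heaviside function. In Theorem~\ref{thm:D} the shape of the data is prescribed on a long bounded interval, and we do not know whether the conclusion holds for the Heaviside function. We also do not prove that the bursts become periodic, or that $u$ converges to a wave in case 3).

The bursts are caused by a delayed feedback. The occupied region lowers the growth rate by $p$ up to a distance $L$ ahead of the front. Beyond this zone the solution decays at some rate $\la$, and inside it at a smaller rate $q$. If the front lags by $d$, so does the edge of the zone, and after a time of order $L$ this puts the front ahead by $(\la-q)d/q$. The lag is amplified exactly when $q<\la/2$. The main difficulty is to show that the resulting oscillation never dies out, since the front is at an unknown phase and errors act for an infinite time. Lemma~\ref{lem:trap} resolves this.

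For \eqref{eq:D}, Berestycki, Nadin, Perthame and Ryzhik \cite{BNPR} constructed waves for all $c\ge2$ and showed that they connect $0$ to $1$ if $\widehat\phi>0$. Hamel and Ryzhik \cite{HR} found the spreading speed and pointed out that the stability of these waves was unknown. Penington \cite{Pen} and Bouin, Henderson and Ryzhik \cite{BHR} obtained the logarithmic delay of Bramson \cite{Bra}, the latter with an error $O(1)$; see \cite{Gra} for nonlocal dispersal with local competition. By Theorem~\ref{thm:D}, this $O(1)$ cannot be replaced by a constant plus $o(1)$, even if $\widehat\phi>0$.

Fronts other than traveling waves have been studied when the equilibrium is unstable \cite{FH,NBLM,Gir}, and in simulations of models with an Allee effect or density-dependent dispersal \cite{Sul}. None of these features is present here. The special role of competition from individuals behind the front was observed, for wave profiles, in \cite{HKNT}.

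We use the logarithmic rescaling of Freidlin \cite{Fre} and Evans and Souganidis \cite{ES}, and barriers with a moving boundary as in \cite{HNRR}. The change of decay rate across a moving edge is known from nonlocally pulled fronts \cite{HS,GL,LNY}. There the motion of the edge is imposed from outside, whereas here the front itself carries the edge.

Section~\ref{sec:est} contains the a priori estimates and the limit $L\to\infty$. In Section~\ref{sec:law} we derive the law of motion of the front. In Section~\ref{sec:osc} we show that this law sustains oscillations, and prove both theorems.

\section{Estimates and rescaling}\label{sec:est}

\subsection{Notation and a priori bounds}

By scaling $u$ and $t$ we may assume that $\theta=\beta=1$. Both equations then read
\[
u_t=\A u+(1-V)u,\qquad V=\phi*u,
\]
with a probability measure $\phi$. Let $H$ be defined by $\A e^{\mu x}=H(\mu)e^{\mu x}$ for real $\mu$ with $|\mu|\le\sigma$. We treat two cases together.
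\begin{enumerate}
\item[(J)] $\A u=\ka(a*u-u)$, with $a=a^+$ and $\ka>1$. We put $\la=\sigma$, $r=0$, $R=\infty$ and $\rho=(1-p)\delta_0+p\delta_1$.
\item[(D)] $\A u=u_{xx}$ and $\sigma=\infty$. We put $\la=1-r=0.79$ and $p=0.328$, and $\rho$ is given by \eqref{eq:rho}.
\end{enumerate}
In both cases set $P:=p+r^2$ and $\varphi:=\rho*\check\rho$. The atoms of $\varphi$ are
\[
\varphi_0=(1-P)^2+p^2>\tfrac12\ \text{ at }0,\qquad \varphi_1=(1-P)p\ \text{ at }\pm1.
\]
In case (D), $\varphi_0=0.5018\ldots$ In case (J), the definition of $p$ means that $\phi=\varphi_0\delta_0+2\varphi_1a^-$. We put
\[
k:=\frac{1-\varphi_0}{\varphi_0}<1,\qquad \eta:=\frac{1-k}{2\varphi_0},\qquad \h(\mu):=H(\mu)+1-r^2-c\mu .
\]
The function $\h$ decreases on $[0,\la]$ and $\h(\la)=0$. Define $q\in(0,\la)$ by $\h(q)=p$. In case (J), $q<\la/2$ is equivalent to $p>\h(\sigma/2)$. In case (D), $q=0.39<\la/2$.

Finally, let $c_0:=\min_{0<\mu\le\sigma}(H(\mu)+1-P)/\mu$, and let $\mu_0$ be the minimizer. Then
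\begin{equation}\label{eq:c0}
H'(\la)<c_0<c,\qquad \la(c-c_0)<1-P.
\end{equation}
Indeed, in case (J), \eqref{A3} reads $\sigma H'(\sigma)\le H(\sigma)+\frac12$. As $p<\frac12$, this gives $\mu_0=\sigma$, $c_0=c-p/\sigma$ and \eqref{eq:c0}. In case (D), $c_0=2\sqrt{0.6279}=1.584\ldots$ and $H'(\la)=1.58$.

Below, $L$ is large, and constants do not depend on $L$, $a^-$ or $u_0$.

\begin{lemma}\label{lem:apriori}
\begin{enumerate}[label=\textup{(\alph*)}]
\item We have $u\le1/\varphi_0+C/L<2$ and $V\le\varphi_0u+k+C/L$. In case \textup{(D)}, $|u_x|\le C$. In case \textup{(J)},
\[
|u(t,x+h)-u(t,x)|\le2e^{-(\ka-1)t}+C\|a(\cdot+h)-a\|_{L^1}.
\]
\item There is $d_0$ such that $u(s,\cdot)\ge\eta$ on $[x-d_0,x+d_0]$ implies $u(t,x)\ge\eta$ for all $t\ge s$.
\item In case \textup{(J)}, the function $f=a*u$ satisfies $|f_t|\le Cf$ and
\[
f(t,x+h)\le Ce^{\sigma|h|}(1+|h|)^\nu f(t,x).
\]
Moreover, $C^{-1}f\le u\le Cf$ for $t\ge1$ and $x\ge-L^2/2$.
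\end{enumerate}
\end{lemma}

\begin{proof}
(a) In case (J), $V\ge\varphi_0u$ gives $u\le1/\varphi_0$. The difference $g=u(\cdot+h)-u$ solves
\[
g_t=\ka(a(\cdot+h)-a)*u-(\ka-1+V(\cdot+h))g-u\,\phi*g .
\]
The last term does not increase $\|g\|_\infty$, because $\varphi_0>\frac12$. In case (D), as long as $u\le2$, parabolic estimates give $|u_x|\le C$. Hence $V\ge\varphi_0u-C/L$, and the maximum principle applies.

(b) Let $\zeta_d(x)=\cos(x/d)$ for $|x|\le\pi d/2$, and $\zeta_d=0$ elsewhere. Since $\A$ is symmetric, $\A\zeta_d\ge-\eps_d\zeta_d$ with $\eps_d\to0$ as $d\to\infty$. By (a), $u$ is a supersolution to $z_t=\A z+(1-k-C/L-\varphi_0z)z$. For large $d$, $\eta\zeta_d$ is a stationary subsolution.

(c) The bounds on $f$ follow from \eqref{A2}, which implies $a*a\le Ca$. Duhamel's formula then gives $u\ge f/C$ for $t\ge1$. Since $V\le1$ where $u\le\eta$, the function $\min\{u,\eta\}$ is a supersolution to $z_t=\A z$. Convolving with $a$ and using Chebyshev's inequality, we get
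\[
f(t)\ge\tfrac\eta2\,e^{(t-s)\A}f(s)\ge C^{-1}e^{-C\sqrt{t-s}}f(s),\qquad s\le t.
\]
Therefore
\[
u(t)\le u_0+\ka\int_0^te^{-(\ka-1)(t-s)}f(s)\,ds\le u_0+Cf(t).
\]
Finally, $u_0=0$ for $x>0$, while $f\ge1/C$ on $[-L^2/2,0]$ by (b).
\end{proof}

The next lemma controls the solution far ahead of the front, uniformly in time.

\begin{lemma}\label{lem:far}
Put $y=x-M(t)$.
\begin{enumerate}
\item[\textup{(J)}] $u\le Ce^{-\sigma y}$ everywhere, and $u\ge C^{-1}(1+y)^{-\nu}e^{-\sigma y}$ for $t\ge1$, $y\ge2L$.
\item[\textup{(D)}] $u\le L^C(1+|y|)e^{rRL-y}$ for $y\ge rRL$, and $u\ge C^{-1}e^{rRL-y}$ for $t\ge1$, $y-2RL\in[2,3]$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Case} (J). Put $z=x-ct$, $v=e^{\sigma z}u$ and $b(h)=\ka a(h)e^{\sigma h}$. Then
\[
v_t=cv_z+\int_\R b(h)\bigl(v(z-h)-v(z)\bigr)dh-Vv,\qquad \int_\R hb(h)\,dh=H'(\sigma)<c.
\]
Let $l(t)=l_0+\eps t$, where $4\eps=c-H'(\sigma)$. Define $\bar v=A(t)(z+2l)^{-\nu}$ for $z\ge-l$, with $A(0)=2(2l_0)^\nu$ and $A$ increasing. For $z<-l$ put $\bar v=2e^{\sigma z}$, which is larger than $v$.

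Let $z\ge-l$ and $\xi=z+2l$. By Taylor's formula, the part of the integral for $\bar v$ over $h\le\xi/2$ is at most $\nu A\xi^{-\nu-1}(H'(\sigma)+o(1))$ as $l_0\to\infty$. The remaining part is at most $C\xi^{-\nu}\int\bar v\le CA\xi^{-\nu}l^{1-\nu}$. On the other hand,
\[
\bar v_t-c\bar v_z=A'\xi^{-\nu}+\nu A(c-2\eps)\xi^{-\nu-1}.
\]
Thus $v\le\bar v$ if $l_0$ is large and $A'=CAl^{1-\nu}$. This $A$ is bounded because $\nu>2$, and the upper bound follows.

For the lower bound, apply the Feynman--Kac formula to $v$ on $[1,t]$. The associated random walk starts at $z$ and has mean velocity $4\eps$. With probability at least $\frac12$, it stays within $C+2\eps s$ of $z+4\eps s$ at all times $s$. On this event its distance ahead of the curve $M$ is at least $2L-C+\eps s$. By the upper bound, the integral of $V$ along the path is then bounded. The path ends at a point $z'\in[0,C(t+y)]$, where $v(1,z')\ge(1+z')^{-\nu}/C$ by Duhamel's formula. Hence $v\ge(t+y)^{-\nu}/C$, which gives the claim.

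\emph{Case} (D). Let $s=t+\mathrm{const}$ and $z=x-2t+\frac32\log s+\mathrm{const}$. Then $v=e^zu$ solves $\mathcal Pv+Vv=0$, where $\mathcal Pv=v_t-v_{zz}+\frac3{2s}(v_z-v)$. For $B=\chi(z)\exp\bigl(-b(s)z^2+\frac{3z}{4s}+d(s)\bigr)$, a direct computation gives
\[
\frac{\mathcal PB}{B}=-(b'+4b^2)z^2-\frac{3z}{4s^2}+d'+\frac9{16s^2}+6b-\frac3{2s}-\frac{\chi''}{\chi}+4b\Bigl(\frac{z\chi'}{\chi}-1\Bigr).
\]

First take $\chi=z$, $b=\frac1{4(s+\sqrt s)}$ and $d=-12s^{-1/2}$. Since $-(b'+4b^2)\ge s^{-5/2}/32$ and $6b-\frac3{2s}\ge-\frac32s^{-3/2}$, we have $\mathcal PB\ge0$. Choose $s=t+L^3$ and $z=x-2t+\frac32\log(s/L^3)-rRL$. Then $v\le CB$ at $t=0$ for $z\ge1$, and on the line $z=1$. Hence $u\le Cze^{-z}$ for $z\ge1$. As $z=y-rRL+O(\log L)$, this is the upper bound.

Next take $s=t\ge1$, $z=x-2t+\frac32\log t-2RL$, $b=\frac1{4s}$, $d=2/s$ and $\chi=z+\frac14e^{-z/2}$. We work to the right of the zero of $\chi$ in $(-1,0)$. There $z\chi'\le\chi$. Also $V\chi\le\chi''$ by the upper bound, since $\phi$ is supported in $\{|x|\le(R+2)L\}$ and $R$ is large. So $\mathcal PB+VB\le0$. The heat kernel, applied to the part of $u_0$ on $2RL+[10,11]$, gives $v\ge C^{-1}e^{(r-2)RL}B$ at $t=1$. This inequality persists for $t\ge1$ and gives the lower bound.
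\end{proof}

\subsection{The limit $L\to\infty$}

Fix $R$. Take $L_n\to\infty$, corresponding solutions $u_n$, and times $s_n$ such that either $s_n=0$ or $s_n/L_n\to\infty$. We put $t_-=0$ in the first case and $t_-=-\infty$ in the second. Define
\[
U_n(t,x)=u_n\bigl(s_n+L_nt,\ M(s_n)+L_nx\bigr),\qquad w_n=L_n^{-1}\log U_n,
\]
and let $V_n$ be $V$ in the same variables. From now on $y:=x-ct$, and $y':=x'-cs$ for a second point $(s,x')$.

A subsequence of $w_n$ converges, locally uniformly in $\{t>t_-\}$, to a continuous function $w\le0$, which we call a \emph{limit}. In case (J) this follows from Lemmas~\ref{lem:apriori}(c) and~\ref{lem:far}, and $w$ is $\sigma$-Lipschitz in $x$.

In case (D) we have $|1-V|\le1$. So, up to an error $t-s$, the function $w_n(t,\cdot)$ is $L_n^{-1}$ times the logarithm of the heat flow started from $U_n(s,\cdot)$. The latter function is locally bounded below by Lemma~\ref{lem:far}. Only a bounded range of points therefore contributes to the derivatives of the heat integral, and the function is locally Lipschitz in $\{t>s\}$, uniformly in $n$. Taking $s$ close to $t$ gives the required equicontinuity.

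By Lemma~\ref{lem:far},
\begin{equation}\label{eq:far}
\begin{aligned}
&\text{(J)}\quad w\le-\sigma y,&&\text{with equality for }y\ge2;\\
&\text{(D)}\quad w\le rR-y,&&\text{with equality for }y=2R.
\end{aligned}
\end{equation}
If $t_-=0$, then $w$ extends continuously to $t=0$, $x<3R$. In case (J), $w(0,x)=\min\{0,-\la x\}$, because $w=0$ for $x\le0$. In case (D), $w(0,x)=\min\{0,-\la x,rR-x\}$, by comparison with the heat flow of $u_0$.

Let $\Omega=\{w=0\}$, with time sections $\Omega_t$. Denote by $\overline U(t,x)$ and $\underline U(t,x)$ the largest and smallest limit points of $U_n(t_n,x_n)$ over all sequences $(t_n,x_n)\to(t,x)$. We use the same notation for $V_n$ and for $V_n':=V_n-\varphi_0U_n$. By Lemma~\ref{lem:apriori}(a), $V_n=\varphi*U_n+o(1)$ and $\overline{V'}\le k$. Finally, put
\[
\Gamma(\tau,z):=\inf_{|\mu|\le\sigma}\{\tau H(\mu)-\mu z\}.
\]

\begin{lemma}\label{lem:LD}
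\begin{enumerate}[label=\textup{(\roman*)}]
\item Let the segment from $(s,x')$ to $(t,x)$, $s<t$, have velocity $H'(\mu)$ with $|\mu|\le\sigma$. If its interior lies in an open set where $\overline V\le v$ a.e., then
\begin{equation}\label{eq:gain}
w(t,x)\ge w(s,x')+(1-v)(t-s)+\Gamma(t-s,x-x').
\end{equation}
\item Let $D\subset\{t>t_0\}$ be open, where $t_0\ge t_-$ is finite. Suppose that $\underline V\ge v$ in $D$, except at countably many times. Then, for $(t,x)\in D$, the value $w(t,x)$ is at most the supremum of the right-hand side of \eqref{eq:gain} over $(s,x')\notin D$, $t_0\le s\le t$. In case \textup{(D)}, only points of $\partial D$ are needed.
\item $\varphi_0\overline U\le1-\underline{V'}$ everywhere, and $\varphi_0\underline U\ge1-\overline{V'}\ge2\varphi_0\eta$ in the interior of $\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the Feynman--Kac formula for the process generated by $\A$.

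(i) Tilt the process exponentially so that its mean path is the segment. By the law of large numbers, it stays in an arbitrarily thin tube with probability tending to one. This gives \eqref{eq:gain} with the integral of $1-\overline V$ along the segment. By Fubini's theorem, $\overline V\le v$ a.e.\ on almost every small translate of a compact subsegment. The continuity of $w$ completes the proof.

(ii) Stop the process when it leaves an open set $D'\Subset D$. By dominated convergence, $\int\sup_{x\in D'_s}(v-V_n(s,x))_+\,ds\to0$. Optional stopping of the exponential martingales bounds the probability of exit near $(s,x')$ by $\exp L_n(\Gamma(t-s,x-x')+\eps)$. Distant exit points are negligible since $U_n\le2$. Cover the other exit points by finitely many small neighborhoods, and then let $D'\uparrow D$.

(iii) Return to the original variables, in which a neighborhood of $(t,x)$ has size of order $L_n$. For the upper bound, compare with the solution to $z'=(1-\underline{V'}+\eps-\varphi_0z)z$, $z(0)=2$, over a long fixed time. The influence of the exterior of the neighborhood tends to zero. For the lower bound use the subsolution $z(t)\zeta_d$, where $z'=(1-\overline{V'}-\eps-\varphi_0z)z$ and $d$ is large. We may start from $z=e^{-o(L_n)}$, so $z$ approaches its limit within a time $o(L_n)$.
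\end{proof}

Suppose that $\overline V\le v$ a.e.\ in $\{w<0\}$ between the times $s$ and $t$. Then, for any $x$ and $x'$,
\begin{equation}\label{eq:lower}
w(t,x)\ge\min\{0,\ w(s,x')+(1-v)(t-s)+\Gamma(t-s,x-x')\}.
\end{equation}
To see this, follow the segment backwards until it meets $\Omega$, and apply (i). In case (J), if the speed exceeds $H'(\sigma)$, first move $x'$ at time $s$ using the Lipschitz bound.

We can always take $v=k<1$ in \eqref{eq:lower}. Thus $\Omega$ contains a forward cone at each of its points, and $\Omega=\{t\ge\vartheta(x)\}$ for a Lipschitz function $\vartheta$.

\section{The motion of the front}\label{sec:law}

Let $X_u^-(t):=\inf\{x\ge-L^2/2\mid u(t,x)<\eta\}$. We will prove by a continuity argument that, at all times,
\begin{equation}\label{eq:B}
M(t)-3L\le X_u^-(t),\qquad X_u(t)\le M(t)+3L,\qquad X_u(t)-X_u^-(t)\le L/2.
\end{equation}
Until Proposition~\ref{prop:boot}, we consider a limit for which \eqref{eq:B} holds up to the rescaled time $t_*+o(1)$, where $t_-<t_*\le\infty$. We work in $\{t<t_*\}$.

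Put $X(t):=\max\Omega_t$ and $Y(t):=X(t)-ct$. If $x\in\Omega_t$, then $\underline U\ge2\eta$ at $x$ at all later times. So \eqref{eq:B} gives
\begin{equation}\label{eq:tight}
(-\infty,X(t)-\tfrac12]\subset\Omega_t,\qquad |Y(t)|\le3.
\end{equation}

\subsection{The competition near the front}

\begin{lemma}\label{lem:comp}
For all but countably many $t$ the following holds.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\overline V(t,x)=(\rho*\1_{\Omega_t})(x)$ for a.a.\ $x$.
\item $\underline V(t,x)\ge r^2$ for all $x\le X(t)+R-1$.
\item $\underline V(t,x)\ge P$ for all $x>X(t)-\frac34$ such that $t>\vartheta(x-1)$.
\end{enumerate}
\end{lemma}

Part (c) includes the points of $\partial\Omega$. It rules out a thin favorable layer at the front, which could change its speed, cf.~\cite{LNY}.

\begin{proof}
Fix $t$ such that $N:=\{\vartheta=t\}+\mathbb Z$ is a null set. This excludes countably many $t$.

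\emph{Step 1.} Let $(-\infty,X(t)-\frac34]\subset A\subset(-\infty,X(t)]$. Since $\rho(\{0\})>\frac12$, the equation $\check\rho*\Theta_A=\1_A$ has a bounded solution, given by a Neumann series. Its value at $x$ depends only on $\1_A$ at $x$ and on $[x+1,\infty)$. Hence $\Theta_A=0$ outside $A$. Moreover,
\begin{equation}\label{eq:WH}
\varphi*\Theta_A=\rho*\1_A,\qquad\text{and this equals $1$ on }A.
\end{equation}

Take $A=\Omega_t$. Let $E$ be the supremum of $|\overline U-\Theta_A|$ and $|\underline U-\Theta_A|$ over $x\notin N$. Both differences vanish outside $A$. On $A\setminus N$, Lemma~\ref{lem:LD}(iii), Fatou's lemma and \eqref{eq:WH} bound them by $kE$. Thus $E=0$, which proves (a).

Let $\varphi^c$ be the absolutely continuous part of $\varphi$. It follows that $\varphi^c*U_n$ tends to $W:=\varphi^c*\Theta_A$ at every point $(t,x)$. Since $\varphi^c\ge r^2\1_{[R,R+1]}*\check\rho$, we have $W\ge r^2\1_{[R,R+1]}*\1_A$. This proves (b).

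\emph{Step 2.} Let $x$ be as in (c). By \eqref{eq:tight}, the points $(t,x-j)$, $j\ge1$, lie in the interior of $\Omega$, while $w(t,x+1)<0$. Choose $(t_n,x_n)\to(t,x)$ along which $V_n\to\underline V(t,x)$. By Lemma~\ref{lem:apriori}(a), along a subsequence,
\[
U_n(t_n+s/L_n,\ x_n-j+\xi/L_n)\to v_j(s,\xi),\qquad j\ge0,\quad (s,\xi)\in\R^2 .
\]
Here $0\le v_j\le1/\varphi_0$, and $v_j\ge2\eta$ for $j\ge1$.

Put $A=\Omega_t\setminus\{x\}$, which does not change $W$, and $d_j=(-1)^j(v_j-\Theta_A(x-j))$. Thus $d_0=v_0$, and \eqref{eq:WH} gives
\begin{gather}
(\partial_s-\A)d_j=v_j\bigl(\varphi_1(d_{j-1}+d_{j+1})-\varphi_0d_j\bigr),\qquad j\ge1,\label{eq:dj}\\
(\partial_s-\A)v_0=(1-V_0)v_0,\qquad V_0=P+\varphi_0v_0-\varphi_1d_1 .\notag
\end{gather}
The system \eqref{eq:dj} is cooperative. If $(e_j)$ is a bounded subsolution on $\R^2$ with $e_0\le0$, then $e_j\le0$ for all $j$. Indeed, let $E=\sup_{j,s,\xi}(e_j)_+$. Comparison with an ODE started at $s\to-\infty$ gives $E\le2\varphi_1E/\varphi_0$, and $2\varphi_1<\varphi_0$.

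Applying this to $-d_j$, we get $d_1\ge0$, so $V_0\le P+\varphi_0v_0$. Therefore
\[
z:=\min\{v_0/(1-P),\ 1/\varphi_0\}\ge v_0
\]
is a supersolution to $z_s=\A z$. With $\gamma=p/(1-P)<1$ we have $\varphi_1(\gamma+\gamma^{-1})=\varphi_0$. So $d_j-\gamma^jz$ is a subsolution to \eqref{eq:dj}, and $d_1\le\gamma z$. Hence $\varphi_1d_1\le p^2v_0/(1-P)\le\varphi_0v_0$, and $\underline V(t,x)=V_0(0,0)\ge P$.
\end{proof}

By (a), $\overline V\le P$ a.e.\ in $\{w<0\}$, so \eqref{eq:lower} holds with $v=P$. Thus $\Omega$ contains the forward cone of speed $c_0$ at each of its points. In particular,
\begin{equation}\label{eq:cone}
X(t)\ge X(s)+c_0(t-s),\qquad s\le t.
\end{equation}

\subsection{The solution ahead of the front}

We call the points of
\[
\F:=\{(s,x')\in\R^2\mid s\le\vartheta(x'-1)\}
\]
\emph{sources}. If $t_-=0$, all points with $s\le0$ are sources. By the cone property, $\F$ is invariant under the shifts by $(-h,-c_0h)$, $h>0$. Also, a backward ray of speed less than $c_0$ from a source lies in the open set $\{x-1\notin\Omega_t\}$. In this set $\overline V\le r^2$ a.e., by \eqref{eq:tight} and Lemma~\ref{lem:comp}(a). So Lemma~\ref{lem:LD}(i) applies to such rays with $v=r^2$.

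\begin{lemma}\label{lem:in}
Let $R$ be large. Then $|Y|\le\frac52$ and $w\le1-\la y$. Moreover, there is a function $I=-\la y+J(t,y)$ on $\{t<t_*\}$ such that
\[
w\le I\ \text{ for }y\le R/4,\qquad\text{with equality on }\F .
\]
In case \textup{(J)}, $J=0$. In case \textup{(D)}, $|J|\le1$ and $J$ has Lipschitz constant $O(R^{-1/2})$; if $t_-=0$, then $J=0$ for $t\le R/10$.
\end{lemma}

\begin{proof}
\emph{Case} (J). Follow the backward ray of velocity $H'(\sigma)<c_0$ from a source until it reaches $\{y\ge2\}$ or $\{t=0\}$. There $w=-\sigma y$. So (i) and \eqref{eq:far} give $w=-\sigma y$ at the source. Since $(t,X(t)+1)\in\F$ and $w\le0$, we get $-1\le Y\le0$.

\emph{Case} (D). By Lemma~\ref{lem:comp}, $\underline V\ge r^2$ for $y<R-4$, and $\overline V=0$ a.e.\ for $y>R+4$. With $\tau=t-s$ and $d=y'-y$, we have
\begin{equation}\label{eq:mid}
(1-r^2)\tau+\Gamma(\tau,x-x')=\la d-\frac{(d-2r\tau)^2}{4\tau}.
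\end{equation}
The bound $w\le4r-\la y$ holds for $y\ge R-4$, by \eqref{eq:far}, and at $t=0$ if $t_-=0$. It extends to all points by (ii) in $\{y<R-4\}$. If $t_-=-\infty$, we let $t_0\to-\infty$ here, and the points at time $t_0$ drop out.

Next, $w=rR-y$ for $R+4\le y\le2R$. This follows from (i) with $v=0$, using a segment from $(0,y)$, or from the line $y=2R$ at a time tending to $-\infty$. Now follow the backward ray of velocity $2\la<c_0$ from a source with $y\le R+4$ to the line $y=R+4$ or to $t=0$. We get $w\ge-4r-\la y$ at the source. Together the two bounds give $-1-4r/\la\le Y\le4r/\la$.

Let $g(s)$ be the value of $w+\la y$ on the line $y=R/2$, and put $g(s)=0$ for $s\le t_-$. Then $|g|\le1$. For $y\le R/4$ define
\[
J(t,y):=\sup_{\tau>0}\Bigl\{g(t-\tau)-\frac{(d-2r\tau)^2}{4\tau}\Bigr\},\qquad d=\frac R2-y,
\]
and put $J(t,y):=J(t,R/4)$ for larger $y$. Clearly $|J|\le1$, and only those $\tau$ with $(d-2r\tau)^2\le8\tau$ matter. For them $d/\tau=2r+O(R^{-1/2})$, and both partial derivatives of the fraction are $O(R^{-1/2})$. This gives the stated properties of $J$.

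By \eqref{eq:mid}, Lemma~\ref{lem:LD}(ii) in $\{y<R/2\}$ gives $w\le I$. If $t_-=0$, the initial points are accounted for by the values $g(s)=0$, $s\le0$. Conversely, a maximizing ray has velocity $2\la+O(R^{-1/2})<c_0$. Applying (i) along it, down to time $0$ if necessary, gives $w\ge I$ at the sources.
\end{proof}

\subsection{The law of motion}

Put $G(\tau,z):=\inf_{|\mu|\le\sigma}\{\tau(\h(\mu)-p)-\mu z\}$, so that
\[
G(t-s,y-y')=(1-P)(t-s)+\Gamma(t-s,x-x').
\]
Define
\[
S(t,x):=\sup\bigl\{I(s,x')+G(t-s,y-y')\ \big|\ (s,x')\in\F,\ s\le t\bigr\}.
\]
The choices $\mu=\la$ and $\mu=q$ show that the contribution of a source is at most
\begin{equation}\label{eq:contr}
\min\{1-\la y-p(t-s),\ 1-qy-(\la-q)y'\}.
\end{equation}
So, for $|y|\le5$, a source which contributes more than $-1$ has $t-s\le C$ and $y'\le C$. Here and in the next proposition, constants do not depend on $R$.

\begin{proposition}\label{prop:law}
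Let $R$ be large. Then $\Omega_t=(-\infty,X(t)]$, the function $X$ is $C$-Lipschitz, and
\begin{equation}\label{eq:law}
x\le X(t)\iff S(t,x)\ge0 .
\end{equation}
Moreover, $w(t,x)\le-C^{-1}\min\{x-X(t),1\}$ for $x\ge X(t)$.
\end{proposition}

\begin{proof}
\emph{Step 1.} Let $X(t)-\frac12\le x\le X(t)+1$. We claim that $S(t,x)\ge0$ implies $w(t,x)=0$. For sources with $s>t_-$, this follows from Lemma~\ref{lem:in} and \eqref{eq:lower}. If $t_-=0$, the sources with $s\le0$ matter only for $t\le C$, and they contribute at most $-\la y-pt$. But for such $t$,
\begin{equation}\label{eq:init}
w(t,x)\ge\min\{0,-\la y-pt\}.
\end{equation}
Indeed, $w=0$ if $x\le c_0t$, and otherwise we apply \eqref{eq:lower} with $s=0$ and $x'=x-H'(\la)t$.

Conversely, we claim that
\begin{equation}\label{eq:upper}
w(t,x)\le\max\{S(t,x),-C^{-1}\}.
\end{equation}
If $(t,x)\in\F$, then $w=I\le S$. Otherwise we apply Lemma~\ref{lem:LD}(ii), with $v=P$, in the open set described in Lemma~\ref{lem:comp}(c). We take $t_0=0$ or let $t_0\to-\infty$. There are three kinds of exit points.
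\begin{itemize}
\item A point with $x'\le X(s)-\frac34$ has $x-x'\ge c_0(t-s)+\frac14$, by \eqref{eq:cone}. Taking $\mu=\mu_0$, we see that it contributes at most $-\mu_0/4$.
\item A source with $y'\le R/4$ contributes at most $S(t,x)$.
\item Sources with $y'>R/4$, and points at a remote time $t_0$, contribute less than $-1$. This is because $w\le1-\la y$, so that \eqref{eq:contr} applies to them.
\end{itemize}
This proves \eqref{eq:upper}.

\emph{Step 2.} Shifting a source by $(-h,-c_0h)$ lowers $I$ by at most $(\la(c-c_0)+O(R^{-1/2}))h$. Also, $\Gamma$ is nondecreasing in $\tau$. By \eqref{eq:c0}, for all $x$ and all $h>0$,
\[
S(t,x-c_0h)\ge S(t,x)+h/C,\qquad S(t-h,x-c_0h)\ge S(t,x)-Ch .
\]
The first inequality shows that $S(t,\cdot)$ decreases at a rate bounded from below. With Step 1, this gives \eqref{eq:law} and $\Omega_t=(-\infty,X(t)]$. It also gives the bound on $w$: use \eqref{eq:upper} for $x\le X(t)+1$, then $w=I\le S$ for $y\le R/4$, and $w\le1-\la y$ beyond. The two inequalities together give $X(t-h)\ge X(t)-Ch$.
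\end{proof}

\begin{proposition}\label{prop:boot}
If $R$ is large and $L\ge L_0(R)$, then \eqref{eq:B} holds for all $t\ge0$. For every limit, the rescaled functions $X_{u_n}$ and $X_{u_n}^-$ converge to $X$ locally uniformly in $(t_-,\infty)$. For each $\eps>0$, if $L$ is large and $t\ge L$, then
\begin{equation}\label{eq:thin}
x\ge0,\quad \eta/4\le u(t,x)<\eta\quad\Longrightarrow\quad|x-X_u(t)|\le\eps L .
\end{equation}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:apriori}(b), $X_u^-(t)\ge X_u^-(s)-d_0$ for $t\ge s$, and $X_u^-(0)\ge0$. Comparison with an exponential gives $X_u(t)\le C(1+t)$.

Suppose that \eqref{eq:B} fails for a sequence $L_n\to\infty$, and let $t_n$ be the infimum of the times of failure. By the above, $t_n/L_n$ is bounded away from $0$. Passing to a subsequence, take $s_n=0$ if $t_n/L_n$ is bounded, and $s_n=t_n$ otherwise. We obtain a limit with $t_*=\lim(t_n-s_n)/L_n$.

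By Proposition~\ref{prop:law}, $X$ extends continuously to $t_*$, and $w(t_*,x)<0$ for $x>X(t_*)$. For $x<X(t_*)$, the point $(t_*,x)$ lies in the interior of $\Omega$, so $\underline U\ge2\eta$ there. Points far to the right are controlled by Lemma~\ref{lem:far}, and points far to the left by the first sentence of this proof. Hence the rescaled $X_{u_n}$ and $X_{u_n}^-$ tend to $X(t_*)$ along any times tending to $t_*$. Since $|Y(t_*)|\le\frac52$, \eqref{eq:B} holds in a neighborhood of $t_n$, which is a contradiction.

We may now take $t_*=\infty$ for every limit. The same argument at an arbitrary time gives the remaining claims.
\end{proof}

\section{Oscillations}\label{sec:osc}

\subsection{The delay law}

For a limit $w$, put $Y_*:=q/\la-1$ and
\[
Z(t):=-\frac{q+w(t,X(t)+1)}{\la}=Y(t)-Y_*-\frac{J(t,Y(t)+1)}{\la}.
\]
Thus $Z$ is the displacement of the front from its steady position. Define
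\[
\Phi(\tau,z,z'):=-\la z-q+G(\tau,z'-z-1).
\]
If $J$ is constant, \eqref{eq:law} becomes
\begin{equation}\label{eq:delay}
Z(t)\ge z'\iff\sup\{\Phi(t-s,z,z')\mid s\le t,\ z\ge Z(s)\}\ge0,
\end{equation}
where $Z(s):=-\infty$ for $s\le t_-$. Let $T:=-1/\h'(q)$ and $T_1:=(\la-q)/p$. Taking $\mu=q$, $\mu=\la$ and $\mu=0$ in the definition of $G$, we get
\begin{align}
\Phi&\le-(\la-q)z-qz',\quad\text{with equality if }\tau=T(1+z-z')\ge0,\label{eq:P1}\\
\Phi&\le p(T_1-\tau)-\la z',\label{eq:P2}\\
\Phi&\le\tau-q-\la z.\label{eq:P3}
\end{align}
Since $\A$ is symmetric, $-\h'$ is concave on $[q,\la]$. It is also positive there, so $p=-\int_q^\la\h'>(\la-q)/(2T)$. Thus $T_1<2T$, and we fix $T'\in(T_1,2T)$.

The following lemma says that, for suitable small $\delta$, the level $-\delta$ cannot be reached without being crossed later.

\begin{lemma}\label{lem:trap}
Let $q<\la/2$. There are arbitrarily small $\delta>0$ with the following property. For some $K>T'$, no continuous function $Z:[0,K]\to[-\delta,\infty)$ with $Z(0)=-\delta$ satisfies both of these conditions:
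\begin{enumerate}[label=\textup{(E\arabic*)}]
\item if $0\le s<t\le K$, $z\ge Z(s)$ and $\Phi(t-s,z,z')>0$, then $Z(t)\ge z'$;
\item for each $t\in[T',K]$ there are $\tau\in[0,T']$ and $z\ge Z(t-\tau)$ with $\Phi(\tau,z,-\delta)\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof $o(1)$ refers to $\delta\to0$.

\emph{Step 1.} The concave function $G(\cdot,-1)$ attains its maximum $q$ only at $T$. Near $(T,-1)$ the function $G$ is smooth, $G_{\tau\tau}<0$, and $-G_z$ is the minimizing $\mu$, which is close to $q$. Hence, near $(T,0,0)$,
\[
\Phi_z\approx-(\la-q),\qquad \Phi_{z'}\approx-q .
\]
The function $f(\tau):=\Phi(\tau,-\delta,-\delta)=\la\delta-q+G(\tau,-1)$ has its maximum at $T$ and two zeros $\tau_1<T<\tau_2$, which tend to $T$. On $[\tau_1,\tau_2]$,
\begin{equation}\label{eq:f}
f(\tau)=\bigl(\tfrac12|G_{\tau\tau}(T,-1)|+o(1)\bigr)(\tau-\tau_1)(\tau_2-\tau).
\end{equation}

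The ratio $\tau_2/\tau_1$ is continuous and strictly increasing in $\delta$, so we can choose a small $\delta$ for which it is irrational. Then there are integers $i,j\ge0$ with
\begin{equation}\label{eq:irr}
\tau_1<j\tau_2-i\tau_1<\tau_2 .
\end{equation}
Put $K=j\tau_2+3T$. Suppose that a function $Z$ as in the statement exists, and let $N:=\{s\in[0,j\tau_2]\mid Z(s)=-\delta\}$.

\emph{Step 2.} Let $s\in N$. By (E1),
\begin{equation}\label{eq:bump}
f(\tau)\le(q+o(1))\bigl(Z(s+\tau)+\delta\bigr),\qquad\tau\in[\tau_1,\tau_2].
\end{equation}
In particular, $N$ does not meet $(s+\tau_1,s+\tau_2)$.

\emph{Step 3.} We show that $Z(s+\tau_1)=Z(s+\tau_2)=-\delta$. Apply (E2) at $t=s+\tau_1+\tau_2+\eps$, where $\eps\ne0$ is small. By \eqref{eq:P1}, the resulting pair $(\tau,z)$ satisfies $|z|\le\delta$. Since $G$ is upper semicontinuous, $\tau=T+o(1)$. Therefore, with $\zeta:=z+\delta\ge0$,
\begin{equation}\label{eq:zeta}
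f(\tau)\ge(\la-q-o(1))\,\zeta .
\end{equation}
In particular, $\tau\in[\tau_1,\tau_2]$.

Put $\tilde\tau:=\tau_1+\tau_2-\tau$, so that $t-\tau=s+\tilde\tau+\eps$. If $\tilde\tau+\eps\in[\tau_1,\tau_2]$, then \eqref{eq:bump}, \eqref{eq:zeta} and \eqref{eq:f} give
\[
f(\tilde\tau+\eps)\le(q+o(1))\zeta\le\Bigl(\frac q{\la-q}+o(1)\Bigr)f(\tau)\le\gamma f(\tilde\tau).
\]
Here $\gamma<1$ is a constant, because $q<\la/2$.

Let $\eps>0$. Since $f$ increases on $[\tau_1,T]$, we must have $\tilde\tau+\eps>T$. As $\eps\downarrow0$, every limit point of $\tilde\tau$ is therefore a zero of $f$ in $[T,\tau_2]$. So $\tilde\tau\to\tau_2$ and $\tau\to\tau_1$, and then $\zeta\to0$ by \eqref{eq:zeta}. As $Z(s+\tilde\tau+\eps)\le\zeta-\delta$, we obtain $Z(s+\tau_2)=-\delta$. Letting $\eps\uparrow0$ gives $Z(s+\tau_1)=-\delta$ in the same way.

Since $0\in N$, it follows by induction that $i\tau_1\in N$ and $j\tau_2\in N$. By \eqref{eq:irr}, this contradicts Step 2.
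\end{proof}

\subsection{Proof of Theorems~\ref{thm:J} and~\ref{thm:D}}

\emph{Step 1: property} (F). The bound on $X_u$ is part of Proposition~\ref{prop:boot}. Fix $L$ and take a sequence of points $(t,x)$ as in (F). The translates of $u$ to these points converge, along a subsequence, to a solution $v$ on $\R^2$ with $\eta\le v\le2$. The lower bound comes from \eqref{eq:B}. If $x$ stays bounded, we also use the growing subsolution from the proof of Lemma~\ref{lem:LD}(iii).

Let $E=\sup|v-1|$. In case (D), parabolic estimates give $|v_x|\le CE$. So in both cases
\[
|\phi*v-1-\varphi_0(v-1)|\le(1-\varphi_0+C/L)E .
\]
Comparison with logistic ODEs started at $t\to-\infty$ gives $\varphi_0E\le(1-\varphi_0+C/L)E$. Hence $E=0$.

In Steps 2--4 we assume that $q<\la/2$.

\emph{Step 2: the first lag.} Consider a limit with $t_-=0$. On bounded time intervals $J=0$, and \eqref{eq:init} gives $Z(s)\ge p(T_1-s)/\la$. Let $t_1=T_1+\eps$ and $\delta_1=p\eps/(2\la)$. We claim that $Z(t_1)<-\delta_1$ if $\eps$ is small.

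Take $t=t_1$ and $z'=-\delta_1$ in \eqref{eq:delay}, and put $\tau=t_1-s$. If $s\le0$, then $\Phi\le-p\eps/2$ by \eqref{eq:P2}. If $s>0$, then $z\ge p(\tau-\eps)/\la$. For $\tau\le q/2$, \eqref{eq:P3} now gives $\Phi\le-q/2+p\eps$. For $\tau>q/2$, \eqref{eq:P1} gives $\Phi\le-C^{-1}+C\eps$. So the supremum is negative, which proves the claim.

Choose $\delta\le\delta_1$ and $K$ by Lemma~\ref{lem:trap}, with $\delta<1$ and $T_1+\la\delta/p<T'$. For a solution $u$, call $t\ge t_1L$ a \emph{lag time} if
\[
-\frac1\la\Bigl(q+\frac1L\log u(t,X_u(t)+L)\Bigr)\le-\delta .
\]
For every limit, the left-hand side converges to $Z$ locally uniformly after rescaling. Therefore $t_1L$ is a lag time when $L$ is large.

\emph{Step 3: lags recur.} We claim that every interval of length $KL$ in $[t_1L,\infty)$ contains a lag time, if $R$ is large and $L\ge L_0(R)$. Suppose that this fails for arbitrarily large $L$. Consider the supremum of the lag times preceding the offending interval, pass to a limit, and move this time to $0$. Then $Z(0)=-\delta$ and $Z\ge-\delta$ on $[0,K]$.

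In case (J), \eqref{eq:delay} gives (E1). It also gives (E2), since \eqref{eq:P2} excludes delays larger than $T'$. This contradicts Lemma~\ref{lem:trap}.

In case (D), suppose that such a limit exists for arbitrarily large $R$, and let $R\to\infty$. The functions $Z$ are uniformly Lipschitz. Along a subsequence, they converge uniformly on $[0,K]$, and $J$ converges locally uniformly to a constant. By \eqref{eq:contr}, only sources at a bounded distance matter in \eqref{eq:law}. So the limiting function satisfies (E1) and, since $\Phi$ is upper semicontinuous, (E2). This contradicts Lemma~\ref{lem:trap} again.

\emph{Step 4: bursts.} Put $\tau=T(1-\delta)$. By \eqref{eq:P1}, $\Phi(\tau,-\delta,0)=(\la-q)\delta>0$. So, for large $R$, \eqref{eq:law} shows that $Z(t)\le-\delta$ implies
\[
Y(t+\tau)-Y(t)\ge\delta-O(R^{-1/2}).
\]
By Proposition~\ref{prop:boot}, for large $L$ every lag time $t$ satisfies
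\begin{equation}\label{eq:burst}
X_u(t+\tau L)-X_u(t)\ge(c\tau+\delta/2)L .
\end{equation}
Together with Step 3 this proves (O), after renaming the constants. In particular, $X_u-M$ has no limit.

Suppose that $u(t,\cdot+\xi(t))\to\psi$, where $\psi$ is a profile with speed $c'$. Choose $x_0$ with $\psi(x_0)=\eta/2$. By continuous dependence on the initial data, for each fixed $s\ge0$,
\[
u(t+s,\ \xi(t)+x_0+c's)\to\eta/2\quad\text{as }t\to\infty .
\]
By \eqref{eq:thin} with $\eps=\delta/8$, we have $|X_u(t+s)-X_u(t)-c's|\le\delta L/4$ for all large $t$. Since $s$ is arbitrary, (F) gives $c'=c$. The choice $s=\tau L$ now contradicts \eqref{eq:burst}. This proves Theorem~\ref{thm:D} and statement 2) of Theorem~\ref{thm:J}.

\emph{Step 5: below the threshold.} Consider case (J) with $q>\la/2$, so that $\gamma:=(\la-q)/q<1$. Take a limit with $t_-=-\infty$, and let $E=\sup|Z|<\infty$. By \eqref{eq:delay} and the inequality in \eqref{eq:P1}, $Z\le\gamma E$. By the equality case, with $z=E$ and $z'=-\gamma E$, we have $Z\ge-\gamma E$. Hence $E=0$, that is, $Y\equiv Y_*$. Since this holds for every such limit, statement 3) of Theorem~\ref{thm:J} follows from Proposition~\ref{prop:boot}. \qed

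\end{document}
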